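\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\bc}{\mathbf{c}}

\begin{document}

\title{Doubly Exponential Decay and the Failure of Uniform\\ Unique Continuation in Periodic Homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a self-adjoint elliptic operator in divergence form, with smooth periodic coefficients on $\R^3$, that has an eigenfunction with doubly exponential decay on the cylinder $\T^2\times\R$. The construction shows that, even for smooth coefficients, the three-ball inequality and the null controllability of the heat equation are not uniform in the period in dimension three, and that doubling and nodal set estimates in periodic homogenization must be at least exponential in the doubling index in dimensions $d\ge4$.
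\end{abstract}

\section{Introduction and main results}

We study quantitative unique continuation for the family of operators
\begin{equation}\label{op}
\cL_\e=-\operatorname{div}\big(A(x/\e)\nabla\big),\qquad \e>0,
\end{equation}
in $\R^d$. The matrix $A=(a_{ij}(y))$ will be called \emph{admissible} if it is real, symmetric, positive definite, of class $C^\infty$, and
\begin{equation}\label{per}
A(y+z)=A(y)\qquad\text{for all } y\in\R^d,\ z\in\Z^d .
\end{equation}

As $\e\to0$, solutions of boundary value problems for $\cL_\e$ approach those of an operator with constant coefficients. The sharp rate in $L^2$ is $O(\e)$; Shen and Zhuge \cite{SZ} proved it in a setting that includes systems of elasticity and mixed boundary conditions. A principal use of such rates is to pass properties of the homogenized operator to $\cL_\e$, with constants independent of $\e$. This program succeeds for H\"older, Lipschitz and $W^{1,p}$ estimates \cite{AL,Sh}. We ask whether it succeeds for unique continuation, whose basic quantitative form is the three-ball inequality
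\begin{equation}\label{three}
\norm{u_\e}_{L^2(B_R)}\le M\,\norm{u_\e}_{L^2(B_r)}^{\alpha}\norm{u_\e}_{L^2(B_1)}^{1-\alpha}
\end{equation}
for solutions of $\cL_\e u_\e=0$ in $B_1$. Here $B_r=B(0,r)$, $0<r<R<1$, $M\ge1$ and $0<\alpha<1$. The classical theory \cite{GL}, applied along chains of balls of radius $\e$, gives (\ref{three}) only with $\alpha=e^{-C/\e}$.

Several results point toward uniformity. Lin and Shen \cite{LS} obtained doubling inequalities and bounds for nodal sets that depend on the doubling index of the solution but not on $\e$. Kenig, Zhu and Zhuge \cite{KZZ} made this dependence explicit. Kenig and Zhu \cite{KZ} proved a version of (\ref{three}) with an additive error that vanishes with $\e$. Armstrong, Kuusi and Smart \cite{AKS1,AKS2} obtained exponentially small errors, and nearly optimal doubling estimates on large scales. For $d\ge3$ the known bounds that hold on all scales are at least exponential in the doubling index, whereas for a fixed smooth operator they are polynomial \cite{GL,Lo}. To our knowledge it has been open whether the error term can be removed, and whether the exponential loss is real.

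These questions are tied to a problem in spectral theory. Periodic self-adjoint operators of second order with regular coefficients are expected to have no eigenvalues, in $\R^d$ as well as in periodic waveguides; see the survey \cite{Ku}. With a variable principal part and $d\ge3$ this is known under additional hypotheses, such as a reflection symmetry \cite{Fr}. Filonov's counterexample \cite{Fi} has coefficients that are H\"older continuous but not Lipschitz. Solutions with superexponential decay in cylinders were constructed by Filonov and Krymskii \cite{FK} and by Krymskii, Logunov and Pagano \cite{KLP}, for equations that are not periodic along the axis.

Our main theorem produces such solutions for equations that are smooth and periodic in every variable. Let $Y=(0,1)^3$.

\begin{thm}\label{thm_main}
Let $d=3$.

{\rm(a)} There are an admissible $A$, numbers $\lambda>0$ and $L>1$, and a real function $U\in C^\infty(\R^3)$, $1$-periodic in $y_1$ and $y_2$, such that $\cL_1U=\lambda U$ in $\R^3$ and, for all $z\in\Z^3$,
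\begin{gather}
\exp\big(-CL^{|z_3|}\big)\le\norm{U}_{L^2(z+Y)}\le\norm{U}_{L^\infty(z+Y)}\le C\exp\big(-cL^{|z_3|}\big),\label{decay}\\
\mathcal H^2\big(\{U=0\}\cap(z+Y)\big)\ge cL^{|z_3|}.\label{nodal}
\end{gather}
Both $\cL_1$ and $U$ are invariant under the reflections $y_1\mapsto-y_1$ and $y_2\mapsto-y_2$.

{\rm(b)} There are an admissible $A$ and a real solution of $\cL_1U=0$ in $\{y_3>1\}$, $1$-periodic in $y_1$ and $y_2$, that satisfies (\ref{decay}) for $z_3\ge1$.
\end{thm}

By (a), the operator $\cL_1$ has an $L^2$ eigenfunction on the cylinder $(\R/\Z)^2\times\R$. It also has one in the waveguide $(0,1)^2\times\R$ with the Neumann condition. In homogenization, the first consequence is that the exponent $e^{-C/\e}$ in (\ref{three}) cannot be improved, apart from the value of $C$.

\begin{thm}\label{thm_three}
For each $d\ge3$ there is an admissible $A$ with the following property. Given $0<r<R<1$, there are $c,C,\e_0>0$ such that, if $\e<\e_0$ and (\ref{three}) holds for all solutions of $\cL_\e u_\e=0$ in $B_1$, then
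\[
\alpha\le C(1+\log M)\,e^{-c/\e}.
\]
\end{thm}

The second consequence is that the estimates of \cite{LS,KZZ} cannot be made polynomial in the doubling index.

\begin{thm}\label{thm_nodal}
For each $d\ge4$ there is an admissible $A$ with the following property. Given $0<R<1$, there are $c,C>0$ such that, for every small $\e$ and with $N=C/\e$, some nonzero solution of $\cL_\e u_\e=0$ in $B_1$ satisfies $\norm{u_\e}_{L^2(B_1)}\le e^N\norm{u_\e}_{L^2(B_R)}$ and
\[
\norm{u_\e}_{L^2(B_R)}\ge\exp\big(e^{cN}\big)\norm{u_\e}_{L^2(B_{R/4})},\qquad
\mathcal H^{d-1}\big(\{u_\e=0\}\cap B_{R/4}\big)\ge e^{cN}.
\]
\end{thm}

In one space dimension the heat equation with rapidly oscillating coefficients is null controllable at a cost independent of $\e$ \cite{LZ,AE}. By the usual duality between control and observation, the next result shows that in three dimensions the cost can be doubly exponential in $1/\e$.

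\begin{thm}\label{thm_heat}
Let $A$ be as in Theorem \ref{thm_main}(a), $\Omega=(0,1)^3$, $D=\partial\Omega\cap\{x_3=0\text{ or }1\}$, and $T>0$. Let $\omega\subset\Omega$ be an open set whose closure misses a plane $\{x_3=a\}$, $0<a<1$. If $1/\e$ is a large integer, there is a nonzero solution of $\partial_sz+\cL_\e z=0$ in $\Omega\times(0,T)$, with $z=0$ on $D$ and $n\cdot A(x/\e)\nabla z=0$ on $\partial\Omega\setminus D$, such that
\[
\norm{z(T)}_{L^2(\Omega)}\ge\exp\big(e^{c/\e}\big)\norm{z}_{L^2(\omega\times(0,T))}.
\]
\end{thm}

The main step in the proof of Theorem \ref{thm_main} is to find a smooth periodic potential $V$ and a decaying solution of
\begin{equation}\label{schr}
-\partial_t^2u-\gamma(t)^2\partial_{x_1}^2u-\gamma(t)^{-2}\partial_{x_2}^2u+V(x,t)u=0\qquad\text{on }\T^2\times\R,
\end{equation}
where $\gamma$ is an explicit periodic function. The solution switches from one plane wave to another, with frequencies that grow geometrically. This mechanism goes back to Pli\'s \cite{Pl} and appears in \cite{Me,Fi,FK,KLP}. Each switch requires a small change of the equation. The difficulty in the periodic case is that this change is repeated in every period, where it acts on all the other waves.

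We use three facts to overcome this. First, a potential perturbs a wave of frequency $k$ only by $O(1/k)$, as in the complex geometrical optics solutions of \cite{SU}. Second, the obstructions to solving the perturbed equation can be removed by Fourier modes of $V$, and waves of very different frequencies need different modes. Third, the two ends of the cylinder compete for the same modes, but the resulting linear conditions are independent, apart from an explicit sequence of exceptions. The exceptional conditions follow from Green's identity.

Theorem \ref{thm_three} carries over to systems of elasticity with smooth coefficients when $d\ge4$ (Remark \ref{rmk_el}). We do not decide whether an admissible operator can have an eigenfunction in $L^2(\R^d)$, nor whether Theorem \ref{thm_nodal} holds for $d=3$.

\section{Preliminaries}

In this section we define the unperturbed operator, the waves, and the function spaces. There are two parameters: a large integer $Q\ge3$, and a number $h$ that is large depending on $Q$. Put
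\[
P=4Q+3,\qquad L=2^{4Q},\qquad\T=\R/(2\pi h^{-1}\Z),\qquad\Lambda=h\Z^2,
\]
and let $\Lambda_+$ consist of the elements of $\Lambda$ with nonnegative components. Until the proof of Theorem \ref{thm_main}, the constants $C$, $c$ and those in $O(\cdot)$ are absolute. Congruences are modulo $P$, and $|\xi|=|\xi_1|+|\xi_2|$ for $\xi\in\Lambda$. Functions of $(x,t)\in\T^2\times\R$ are real and even in each of $x_1$, $x_2$. Thus $f=\sum_{\eta\in\Lambda}f_\eta(t)e^{i\eta\cdot x}$ with real coefficients $f_\eta$, which are determined by those with $\eta\in\Lambda_+$.

Fix $g\in C^\infty(\R)$ that equals $1/2$ on $(-\infty,-1/8]$, equals $2$ on $[1/8,\infty)$, and increases strictly in between. For $|t-n|\le1/2$, where $n\equiv r$ and $0\le r<P$, define
\[
\gamma(t)=\begin{cases}1/2&\text{if }r=0,\\ g(t-n)&\text{if $r$ is odd},\\ g(n-t)&\text{if $r$ is even and }r\ne0.\end{cases}
\]
Since $P$ is odd, $\gamma$ is smooth, even and $P$-periodic. Let
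\[
H_0=-\partial_t^2-\gamma^2\partial_{x_1}^2-\gamma^{-2}\partial_{x_2}^2,\qquad
\sigma_\eta(t)=\big(\gamma^2\eta_1^2+\gamma^{-2}\eta_2^2\big)^{1/2}.
\]
For $n\in\Z$ write $|n|=jP+r$ with $0\le r<P$, and set
\begin{equation}\label{kn}
k_n=\begin{cases}2^{4Qj+r+2Q+1}h&\text{if }n\ge0,\\ 2^{4Qj+r}h&\text{if }n<0,\end{cases}
\qquad
\zeta_n=\begin{cases}k_ne_1&\text{if $r$ is odd},\\ k_ne_2&\text{if $r$ is even}.\end{cases}
\end{equation}
The $n$th wave is $\bc_n=2\cos(\zeta_n\cdot x)$. It is used on $I_n=[n-\frac34,n+\frac34]$, and its rate of decay is $\tau_n=\sigma_{\zeta_n}$. We call $n$ \emph{regular} if $n\not\equiv0$. The definitions give the following facts.
\begin{itemize}
\item[(W1)] If $n$ is regular, $\tau_n/k_n=g(|t|-|n|)$ on $I_n$. Otherwise $\tau_n=2k_n$ on $I_n$.
\item[(W2)] If $|m-n|=1$ and $|m|>|n|$, then $k_m\le2k_n$, and on $I_m\cap I_n$ we have $\tau_n=2k_n$ and $\tau_m\le k_n$.
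\item[(W3)] Let $m\equiv n$ be regular and distinct. If they have the same sign, then $\zeta_m=L^l\zeta_n$ for an integer $l\ne0$. If they have opposite signs, then $\zeta_m\perp\zeta_n$.
\item[(W4)] The numbers $k_n/h$ are powers of $2$, at least $2$, and each value occurs at most four times. If $n\equiv0$ and $n\neq0$, then $k_0/k_n\le2L^{-1/2}$.
\end{itemize}

\begin{lem}\label{lem_wkb}
For $\eta\in\Lambda$ and $n\in\Z$, the equation $y''=\sigma_\eta^2y$ has positive solutions $y_\eta^\pm$ on $I_n$ with $(\log y_\eta^\pm)'=\pm\sigma_\eta+O(1)$.
\end{lem}

\begin{proof}
For $\eta=0$ take $y^\pm=1$. Otherwise $\sigma=\sigma_\eta$ is positive and $|\sigma'|\le C\sigma$. Let $y^+=1$ and $(y^+)'=\sigma$ at the left endpoint. Then $y^+$ and $s=(y^+)'/y^+$ stay positive, and
\[
(s-\sigma)'=-(s+\sigma)(s-\sigma)-\sigma'.
\]
Hence $|s-\sigma|\le\sup|\sigma'|/\sigma\le C$. For $y^-$ start from the right endpoint.
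\end{proof}

Let $\phi_n$ be a positive multiple of $y^-_{\zeta_n}$ if $n>0$, and of $y^+_{\zeta_n}$ if $n<0$. Then $H_0(\phi_n\bc_n)=0$ on $I_n$. For $n=0$ we use a potential well. Fix a smooth odd function $\chi$ with $|\chi|\le1$ and $\chi=1$ on $[1,\infty)$, and put
\[
\phi_0(t)=\exp\Big(-2k_0\int_0^t\chi(k_0s)\,ds\Big),\qquad V_0=\phi_0''/\phi_0-4k_0^2 .
\]
The function $V_0$ is supported in $|t|\le1/k_0$ and $\norm{V_0}_{L^1}\le Ck_0$. We extend it $P$-periodically. Note that $(H_0+V_0)(\phi_0\bc_0)=0$ on $I_0$, and that $V_0=0$ on $I_n$ for regular $n$.

Normalize the $\phi_n$ so that $\phi_n=\phi_{n+1}$ at $n+1/2$, and define the continuous function $\Phi$ by $\Phi=\phi_n$ on $[n-\frac12,n+\frac12]$. Let $\theta_n(t)=\theta(t-n)$, where $\theta\in C_0^\infty(-\frac34,\frac34)$, $0\le\theta\le1$, and $\theta=1$ on $[-\frac58,\frac58]$. If $|m-n|=1$, then on $I_n\cap\operatorname{supp}\theta_m'$ we have $\theta_n=1$, and (W2) gives
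\begin{equation}\label{sub}
\phi_m/\phi_n\le Ce^{-(k_m+k_n)/24}.
\end{equation}
Indeed, on $I_m\cap I_n$ the two rates differ by at least $(k_m+k_n)/3$, and the set in question is at distance at least $1/8$ from the point where $\phi_m=\phi_n$, on the side where $\phi_n$ is larger.

Put $\rho=1/100$ and $\omega_n(\eta)=\exp\big(\rho\min_\pm|\eta\pm\zeta_n|\big)$. For a function $y$ on $I_n$ write $[y]_n=k_n\norm{y}_\infty+\norm{y'}_\infty$. We use the norms
\[
\norm{v}_{X_n}=\sum_\eta\omega_n(\eta)[v_\eta]_n,\qquad
\norm{f}_{F_n}=\sum_\eta\omega_n(\eta)\norm{f_\eta}_{L^1(I_n)},
\]
where $v_\eta\in C^1(I_n)$, and, for potentials, $\norm{W}_*=\sum_\xi e^{\rho|\xi|}\sup_n\norm{W_\xi}_{L^1(I_n)}$. Since $\omega_n(\eta+\xi)\le e^{\rho|\xi|}\omega_n(\eta)$,
\begin{equation}\label{prod}
\norm{Wv}_{F_n}\le k_n^{-1}\norm{W}_*\norm{v}_{X_n},\qquad \norm{\bc_n}_{X_n}=2k_n .
\end{equation}

We look for a solution of the form
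\begin{equation}\label{ansatz}
u=\sum_n\theta_n\phi_nz_n,\qquad z_n=\bc_n+v_n,\qquad v_n\in X_n .
\end{equation}
On $I_n$ define
\[
R_n=\phi_n^{-1}\sum_{m=n\pm1}\big\{2\theta_m'\,\partial_t(\phi_mz_m)+\theta_m''\phi_mz_m\big\}.
\]
By (\ref{sub}), the bound $\omega_n\le e^{\rho(k_m+k_n)}\omega_m$, and $\frac1{24}-\frac1{100}>\frac1{32}$,
\begin{equation}\label{Rn}
\norm{R_n}_{F_n}\le C\sum_{m=n\pm1}e^{-(k_m+k_n)/32}\norm{z_m}_{X_m}.
\end{equation}
For $n\ne0$ let $T_n=\phi_n^{-1}H_0\phi_n$ and $\widetilde V_n=V_0$. Let $T_0=\phi_0^{-1}(H_0+V_0)\phi_0$ and $\widetilde V_0=0$. For any potential $W$, the operator $H=H_0+V_0+W$ then satisfies
\begin{equation}\label{Hu}
Hu=\sum_n\theta_n\phi_n\,(T_nv_n-f_n),\qquad f_n=R_n-(\widetilde V_n+W)(\bc_n+v_n).
\end{equation}

\section{Resonant frequencies}

In this section we solve $T_nv=f$ modulo explicit obstructions, and we determine the Fourier modes of $W$ that will remove them. The operator $T_n$ acts on the coefficient $v_\eta$ as an ordinary differential operator $T_{n,\eta}$.

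Given $n$ and $\eta$, let $p$ and $q$ be the absolute values of the components of $\eta$ parallel and perpendicular to $\zeta_n$. For regular $n$, (W1) gives
\[
\sigma_\eta^2-\tau_n^2=g^2\big(p^2-k_n^2+g^{-4}q^2\big),\qquad g=g(|t|-|n|).
\]
This function takes both signs on $I_n$ exactly when
\begin{equation}\label{res}
q^2/16<k_n^2-p^2<16q^2 .
\end{equation}
In that case it changes from positive to negative as $|t|$ increases, at a point $t_*=t_*(n,\eta)$ with $|t_*-n|<1/8$.

We call $(n,\eta)$ \emph{resonant} if $n$ is regular and (\ref{res}) holds, or if $n=0$ and $\sigma_\eta\le\tau_0$ on $I_0$. There are no resonant pairs with $n\equiv0$, $n\ne0$. For these $n$ the function $\sigma_\eta-\tau_n$ is constant on $I_n$.

For a resonant pair with $n\neq0$, let $K=K_{n,\eta}$ be the multiple of $\phi_ny_\eta^{+}$ (if $n>0$) or of $\phi_ny_\eta^{-}$ (if $n<0$) with $K(t_*)=1$. Then
\begin{equation}\label{K}
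(\log K)'=\operatorname{sgn}(n)\,(\sigma_\eta-\tau_n)+O(1).
\end{equation}
Therefore $K\le C$ on $I_n$. Since $|\sigma_\eta-\tau_n|\le Ck_n|t-t_*|$, we also have $K\ge c$ for $|t-t_*|\le3k_n^{-1/2}$. Fix a nonzero $\beta_0\in C_0^\infty(-1,1)$ with $\beta_0\ge0$. Let $\beta_{n,\eta}$ be the multiple of $\beta_0(k_n^{1/2}(t-t_*))$ with $\int K\beta_{n,\eta}=1$. Its $L^1$ norm lies between $c$ and $C$.

\begin{lem}\label{lem_solve}
There are linear operators $G_{n,\eta}:L^1(I_n)\to W^{2,1}(I_n)$ and $\Pi_{n,\eta}:L^1(I_n)\to L^1(I_n)$ such that $T_{n,\eta}G_{n,\eta}f=f-\Pi_{n,\eta}f$, $\norm{\Pi_{n,\eta}}\le C$, and
\[
[G_{n,\eta}f]_n\le C\norm{f}_{L^1}\quad(n\ne0),\qquad[G_{0,\eta}f]_0\le Ck_0^2\norm{f}_{L^1}.
\]
If $(n,\eta)$ is not resonant, then $\Pi_{n,\eta}=0$. Otherwise $\Pi_{n,\eta}$ is a projection onto a finite-dimensional space $E_{n,\eta}\subset C_0^\infty(n-\frac14,n+\frac14)$. For $n\neq0$ it is $\Pi_{n,\eta}f=\beta_{n,\eta}\int K_{n,\eta}f$.
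\end{lem}

\begin{proof}
Let $n>0$; the case $n<0$ follows by reflection. Write $I_n=[a,b]$ and omit the indices. With $y=\phi v$, we must solve $-y''+\sigma^2y=\phi\,(f-\Pi f)$ with the bound $k|y|+|y'|\le C\phi\norm{f}_{L^1}$.

\emph{Case 1: $\sigma\le\tau$ on $I_n$.} The solution with zero Cauchy data at $b$ is
\[
y(t)=-\int_t^bS(t,s)\phi(s)f(s)\,ds,\qquad S(t,s)=y^-(t)y^-(s)\int_t^s\frac{dr}{y^-(r)^2}.
\]
For $t\le r\le s$, Lemma \ref{lem_wkb} gives
\[
\frac{y^-(t)\phi(r)}{y^-(r)\phi(t)}\le C,\qquad \frac{y^-(s)}{y^-(r)}\le C,\qquad\frac{\phi(s)}{\phi(r)}\le Ce^{-k(s-r)/2}.
\]
Hence $S(t,s)\phi(s)/\phi(t)\le C/k$. Since $\partial_tS=(\log y^-)'(t)S-y^-(s)/y^-(t)$, we also have $|\partial_tS|\phi(s)/\phi(t)\le C$. This gives the required bound.

\emph{Case 2: $\sigma\ge\tau$ on $I_n$.} Here $\sigma\ge ck$. Normalize the Wronskian of $y^-$ and $y^+$ to be $1$. Then $y^+y^-\le C/\sigma$ for large $h$. Take
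\begin{equation}\label{green}
y(t)=y^-(t)\int_a^ty^+\phi f+y^+(t)\int_t^by^-\phi f .
\end{equation}
For $s\ge t$ we have $(y^-\phi)(s)\le C(y^-\phi)(t)$, and for $s\le t$ we have $(y^+\phi)(s)\le C(y^+\phi)(t)$. Thus $\sigma|y|+|y'|\le C\phi\norm{f}_{L^1}$.

\emph{Case 3: $(n,\eta)$ is resonant.} Again $\sigma\ge ck$. We apply (\ref{green}) to $\tilde f=f-\Pi f$, which satisfies $\int_a^b y^+\phi\tilde f=0$. For $t\le t_*$ the argument of Case 2 applies. For $t\ge t_*$ we replace $\int_a^t$ by $-\int_t^b$ in the first term, and use $(y^+\phi)(s)\le C(y^+\phi)(t)$ for $s\ge t$.

Now let $n=0$. Then
\[
T_{0,\eta}v=-v''-2(\phi_0'/\phi_0)v'+mv,\qquad m=\sigma_\eta^2-\tau_0^2\in\tfrac14h^2\Z,\qquad|\phi_0'/\phi_0|\le2k_0 .
\]
We regard this operator as defined on $[-1,1]$.

\emph{Case 4: $m>0$.} Then $m\ge1$. Let $v_\pm$ be the homogeneous solution with $v_\pm=1$ and $v_\pm'=0$ at $t=\mp1$. The functions $s_\pm=\pm v_\pm'/v_\pm$ are nonnegative and satisfy $|\pm s_\pm'-m+s_\pm^2|\le4k_0s_\pm$. Consequently
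\[
c\min\big(m/k_0,\sqrt m\big)\le s_\pm\le4k_0+\sqrt m\qquad\text{on }I_0 .
\]
(If $s_\pm$ is below the lower bound, then $\pm s_\pm'\ge m/2$.) Consider the Green function $G(t,s)$ that equals $v_\pm(t)/\{v_\pm(s)(s_+(s)+s_-(s))\}$ for $\pm(s-t)\ge0$. It satisfies $k_0|G|+|\partial_tG|\le Ck_0^2$ on $I_0\times I_0$, and it defines $G_{0,\eta}$.

\emph{Case 5: $m\le0$.} Let $v^R$ and $v^L$ solve $T_{0,\eta}v=f$ with zero Cauchy data at the right and left endpoint of $I_0$, respectively. We use the argument of Case 1 for $t\ge1/k_0$, and Gronwall's inequality for $|t|\le1/k_0$, where $|m|\le4k_0^2$. This gives
\[
k_0|v^R|+|(v^R)'|\le C\norm{f}_{L^1}\qquad\text{for }t\ge-1/k_0 .
\]
The same bound holds for $v^L$ when $t\le1/k_0$. With $\chi_1(t)=\frac12(1+\chi(k_0t))$, define
\[
G_{0,\eta}f=\chi_1v^R+(1-\chi_1)v^L,\qquad\Pi_{0,\eta}f=[T_{0,\eta},\chi_1](v^L-v^R).
\]
The identity and the bounds in the lemma follow. The range of $\Pi_{0,\eta}$ lies in the space $E_{0,\eta}$ of functions $T_{0,\eta}(\chi_1z)$ with $T_{0,\eta}z=0$. If $f=T_{0,\eta}(\chi_1z)$, then $v^L=\chi_1z$ and $v^R=(\chi_1-1)z$. Hence $\Pi_{0,\eta}f=f$.
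\end{proof}

From now on resonant pairs are taken with $\eta\in\Lambda_+$. For such a pair $p\le k_n$. Let $\xi^\pm(n,\eta)\in\Lambda_+$ have component $k_n\pm p$ parallel to $\zeta_n$, and component $q$ perpendicular to it. By evenness,
\begin{equation}\label{Wc}
(W\bc_n)_\eta=W_{\xi^-}+W_{\xi^+},\qquad\omega_n(\eta)=e^{\rho|\xi^-|},\qquad|\xi^+|=|\xi^-|+2p .
\end{equation}
The obstruction at $(n,\eta)$ will be removed by the coefficient $W_{\xi^-}(t)$, for $t$ near $n$. Since $W$ has to be $P$-periodic, two distinct resonant pairs compete if $n\equiv n'$ and $\xi^-(n,\eta)=\xi^-(n',\eta')$. We then call them \emph{partners}.

\begin{lem}\label{lem_geom}
Let $(n,\eta)$ and $(n',\eta')$ be resonant, with $n\equiv n'$.
\begin{itemize}
\item[\rm(a)] If they are partners, then $nn'<0$. In particular, a pair has at most one partner.
\item[\rm(b)] Suppose that $p>0$ and $\xi^+(n,\eta)=\xi^-(n',\eta')$. Then $(n',\eta')$ has no partner, it determines $(n,\eta)$, and $k_n\le5k_{n'}$.
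\item[\rm(c)] If $n\ne0$, then $k_n\le16|\xi^-(n,\eta)|^2$.
\end{itemize}
\end{lem}

\begin{proof}
For fixed $n$ the map $\eta\mapsto\xi^-$ is injective, and the parallel component of $\xi^-$ is at most $k_n$. If $n\equiv0$, then $n=n'=0$, so the hypotheses of (a) and (b) cannot hold.

Let $n$ be regular, and let $a=k_n-p\geq h$. Since $ak_n\le k_n^2-p^2\le2ak_n$, (\ref{res}) gives
\begin{equation}\label{cres}
q^2/(32a)<k_n<16q^2/a,\qquad|\xi^-|\le5k_n .
\end{equation}
This proves (c). It also shows that $\xi^-$ and the direction of $\zeta_n$ determine $k_n$ up to a factor $512<L$. With (W3) this proves (a).

In (b), suppose first that $nn'>0$. Then $k_{n'}\ge k_n+p>k_n$, so $k_{n'}\ge Lk_n$. Applying (\ref{cres}) to $(n',\eta')$, we get $q^2>(k_n+p)k_{n'}/16\ge Lk_n^2/16$. This contradicts $q^2<16k_n^2$. Hence $nn'<0$. A partner of $(n',\eta')$ would have an index of the same sign as $n$, and the argument just given excludes this. The direction of $\zeta_n$ is perpendicular to $\zeta_{n'}$, and the corresponding component of $\xi^+$ lies between $k_n$ and $2k_n$. By (W3) this determines $n$, and then $\eta$. Finally, $k_n\le|\xi^+|\le5k_{n'}$ by (\ref{cres}).
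\end{proof}

The next lemma is the reason for the different definitions of $k_n$ on the two sides in (\ref{kn}).

\begin{lem}\label{lem_cross}
For each integer $i\ge1$ there is exactly one pair of regular indices $n_i>0>n_i'$ with $n_i-n_i'=iP$ and $1/4<k_{n_i}/k_{n_i'}<4$. It satisfies $k_{n_i}=k_{n_i'}$, and $(n_i',\zeta_{n_i})$ is resonant. If $\beta_i=\beta_{n_i',\zeta_{n_i}}$, then
\begin{equation}\label{max}
\Phi(t)\Phi(t+iP)\ge c\,S_i\quad\text{on }\operatorname{supp}\beta_i,\qquad\text{where } S_i=\sup_{s\in\R}\Phi(s)\Phi(s+iP).
\end{equation}
\end{lem}

\begin{proof}
Let $0\le n\le iP$ and $n'=n-iP$. Write $n=jP+r$ and $\Delta(n)=\log_2(k_n/k_{n'})$. By (\ref{kn}),
\[
\Delta(n)=\begin{cases}4Q(2j-i)+2Q+2r-2&\text{if }1\le r<P,\\ 4Q(2j-i)+2Q+1&\text{if }r=0,\ j<i,\\ 4Qi&\text{if }n=iP.\end{cases}
\]
For regular $n$ this number is even. It vanishes only when $i-2j=1$ and $r=Q+1$, or when $i-2j=2$ and $r=3Q+1$. Exactly one of these cases occurs, and it defines $n_i$. Since $Q\ge3$, the formula also shows that $\Delta(n_i\pm1)=\pm2$, that $\Delta(n)\le-4$ for $n<n_i-1$, and that $\Delta(n)\ge4$ for $n>n_i+1$. The pair $(n_i',\zeta_{n_i})$ has $p=0$ and $q=k_{n_i'}$, so it satisfies (\ref{res}).

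Let $\Psi(t)=\log\Phi(t)+\log\Phi(t+iP)$. If $|t-n'|<1/2$ and $n'<0<n$, then
\[
\Psi'(t)=\tau_{n'}(t)-\tau_n(t+iP)+O(1).
\]
Recall that $k_n/2\le\tau_n\le2k_n$ and that $h$ is large. Thus $\Psi'>0$ where $\Delta\le-4$, and $\Psi'<0$ where $\Delta\ge4$. This remains true for $n=0$ and for $n'=0$, because $|\phi_0'/\phi_0|\le2k_0$. Outside the range $0\le n\le iP$ the two terms of $\Psi$ are monotone in the same sense: both increase on the left and both decrease on the right.

Three unit intervals remain. On them, $\tau_{n'}(t)-\tau_n(t+iP)$ is nonnegative to the left of $t_*=t_*(n_i',\zeta_{n_i})$ and nonpositive to the right. Hence $\Psi\le\Psi(t_*)+C$ on $\R$. Near $t_*$ we have $|\Psi'|\le C+Ck_{n_i}|t-t_*|$, and (\ref{max}) follows.
\end{proof}

We call the pairs $(n_i',\zeta_{n_i})$ \emph{exceptional}, and we let $\cR$ be the set of all other resonant pairs. Partners that both lie in $\cR$ can be treated independently.

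\begin{lem}\label{lem_dual}
For each $(n,\eta)\in\cR$ there is a linear map $B_{n,\eta}:E_{n,\eta}\to C_0^\infty(n-\frac14,n+\frac14)$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\Pi_{n,\eta}B_{n,\eta}w=w$. If the pair has no partner in $\cR$, then $B_{n,\eta}w=w$.
\item[\rm(b)] If $(n',\eta')\in\cR$ is its partner, then $\Pi_{n',\eta'}\big[(B_{n,\eta}w)(\cdot+n-n')\big]=0$.
\item[\rm(c)] $\norm{B_{n,\eta}w}_{L^1}\le Ck_n^{1/2}\norm{w}_{L^1}$. For $n\ne0$ and $j\geq0$, also $\norm{\partial_t^jB_{n,\eta}w}_\infty\le C_jk_n^{1+j/2}\norm{w}_{L^1}$.
\end{itemize}
\end{lem}

\begin{proof}
Only the case of a partner $(n',\eta')\in\cR$ needs an argument. By Lemma \ref{lem_geom} and (W3), $\zeta_n\perp\zeta_{n'}$. The equality of the two frequencies $\xi^-$ then reads
\[
\eta+\eta'=\zeta_n+\zeta_{n'} .
\]
By (\ref{res}), both pairs have $q>0$. If both had $p=0$, then $\eta=\zeta_{n'}$ and $\eta'=\zeta_n$, and (\ref{res}) would give $1/4<k_n/k_{n'}<4$. One of the two pairs would then be exceptional. So at least one of $\eta$, $\eta'$ has both components at least $h$. The inequality $\sqrt{a^2+b^2}\le a+b-\frac12\min(a,b)$, for $a,b\ge0$, now yields
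\[
\sigma_\eta+\sigma_{\eta'}\le\tau_n+\tau_{n'}-h/4 .
\]
Put $K=K_{n,\eta}$ and $\widetilde K=K_{n',\eta'}(\cdot+n'-n)$. Since $nn'<0$, it follows from (\ref{K}) that $|(\log(\widetilde K/K))'|\ge1$ on $I_n$.

Let $\ell=k_n^{-1/2}$. Let $b_\pm$ be the multiple of $\beta_0((t-t_*)/\ell\mp2)$ with $\int Kb_\pm=1$, so that $\norm{b_\pm}_{L^1}\le C$. The numbers $r_\pm=\int\widetilde Kb_\pm$ are averages of $\widetilde K/K$ over two intervals at distance $2\ell$. Hence one of them is at least $e^{2\ell}$ times the other. Define
\[
B_{n,\eta}\beta_{n,\eta}=\frac{r_+b_--r_-b_+}{r_+-r_-}.
\]
This function has integral $1$ against $K$ and integral $0$ against $\widetilde K$. Its coefficients $r_\pm/(r_+-r_-)$ are bounded by $C/\ell$, which gives (c).
\end{proof}

\section{Solutions with doubly exponential decay}

This section contains the proof of Theorem \ref{thm_main}. The unknowns are the functions $v_n$ in (\ref{ansatz}) and a family $w=(w_{n,\eta})$, with $w_{n,\eta}\in E_{n,\eta}$ for $(n,\eta)\in\cR$. We set
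\[
\norm{w}=\sum_{(n,\eta)\in\cR}k_n^{1/2}\,\omega_n(\eta)\norm{w_{n,\eta}}_{L^1}.
\]
The potential $W=W[w]$ is defined by
\begin{equation}\label{defW}
W_\xi(t)=\sum_{\substack{(n,\eta)\in\cR\\ \xi^-(n,\eta)=\xi}}\ \sum_{l\in\Z}(B_{n,\eta}w_{n,\eta})(t+lP),\qquad\xi\in\Lambda_+ .
\end{equation}
It is $P$-periodic in $t$. By (\ref{Wc}) and Lemma \ref{lem_dual}(c),
\begin{equation}\label{Wnorm}
\norm{W}_*\le C\norm{w}.
\end{equation}
Moreover $W\in C^\infty$ whenever $\norm{w}<\infty$. Indeed, only finitely many pairs have $n=0$. For the others, Lemmas \ref{lem_geom}(c) and \ref{lem_dual}(c) show that each derivative costs a power of $|\xi|$, which the weight $e^{\rho|\xi|}$ absorbs.

On $I_n$, only terms of (\ref{defW}) with indices congruent to $n$ are nonzero. Hence Lemma \ref{lem_dual}(a),(b) gives
\begin{equation}\label{diag}
\Pi_{n,\eta}W_{\xi^-(n,\eta)}=w_{n,\eta}\qquad\text{for }(n,\eta)\in\cR .
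\end{equation}
Let $\delta=e^{-h/32}$. Let $M_n=Qk_0$ if $n\equiv0$ and $n\ne0$, and $M_n=1$ otherwise. By (W4), $M_n\le k_n$.

\begin{lem}\label{lem_fixed}
If $Q$ is large, and $h$ is large depending on $Q$, there are $w$ and $(v_n)$, with $\norm{w}\le\delta$ and $\norm{v_n}_{X_n}\le M_n$, such that the function $u$ in (\ref{ansatz}) satisfies
\begin{equation}\label{resid}
Hu=\sum_{i\ge1}c_i\,\Phi(t)\beta_i(t)\,\bc_{n_i}(x)
\end{equation}
for a bounded sequence of real numbers $c_i$.
\end{lem}

\begin{proof}
Consider the closed unit ball of the Banach space of pairs $(w,v)$ with norm
\[
\max\Big\{\delta^{-1}\norm{w},\ \sup_nM_n^{-1}\norm{v_n}_{X_n}\Big\}.
\]
With $f_n$ as in (\ref{Hu}), define a map $(w,v)\mapsto(\hat w,\hat v)$ by
\begin{align*}
(\hat v_n)_\eta&=G_{n,\eta}(f_n)_\eta,\\
\hat w_{n,\eta}&=\begin{cases}\Pi_{n,\eta}\big[(R_n-Wv_n)_\eta-W_{\xi^+(n,\eta)}\big]&\text{if }p>0,\\[2pt]
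\frac12\,\Pi_{n,\eta}(R_n-Wv_n)_\eta&\text{if }p=0.\end{cases}
\end{align*}
Each term is affine or bilinear in $(w,v)$. Each bound below controls both the size of the term and its Lipschitz constant on the unit ball.

By (\ref{prod}), (\ref{Rn}) and (\ref{Wnorm}), the $F_n$ norms of $R_n$, $W\bc_n$ and $Wv_n$ are bounded by
\[
Ce^{-k_n/32},\qquad C\delta,\qquad C\delta M_n/k_n,
\]
respectively. The term $\widetilde V_n(\bc_n+v_n)$ is present only if $n\equiv0$ and $n\ne0$. Its norm is then bounded by $Ck_0+Ck_0M_n/k_n$. By Lemma \ref{lem_solve} and (W4), the bound for $M_n^{-1}\norm{\hat v_n}_{X_n}$ is
\begin{equation}\label{small1}
Ck_0^2\,\delta+CQ^{-1}+CL^{-1/2}.
\end{equation}

For $\hat w$, we first consider the term with $W_{\xi^+}$. By Lemma \ref{lem_geom}(b), either $W_{\xi^+}$ vanishes on $I_n$, or it is a translate there of a single $w_{n',\eta'}$, with $k_n\le5k_{n'}$. Each $(n',\eta')$ occurs in this way at most once. Since $p\ge h$, (\ref{Wc}) gives $\omega_n(\eta)\le e^{-2\rho h}\omega_{n'}(\eta')$. So this term contributes at most $Ce^{-2\rho h}\norm{w}$ to $\norm{\hat w}$.

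We also note that $M_n=1$ for every $n$ that belongs to a resonant pair. The bound for $\delta^{-1}\norm{\hat w}$ is therefore
\begin{equation}\label{small2}
Ce^{-2\rho h}+C\delta^{-1}\sum_nk_n^{1/2}e^{-k_n/32}+C\sum_nk_n^{-1/2}.
\end{equation}
By (W4), this tends to $0$ as $h\to\infty$. We choose first $Q$ and then $h$ so that (\ref{small1}) and (\ref{small2}) are less than $1/2$. The map is then a contraction of the unit ball, and it has a fixed point.

Let $(n,\eta)\in\cR$. Then $\widetilde V_n=0$ on $I_n$, and $\xi^+=\xi^-$ if $p=0$. By (\ref{Wc}) and (\ref{diag}), the equation $\hat w_{n,\eta}=w_{n,\eta}$ says exactly that $\Pi_{n,\eta}(f_n)_\eta=0$. So by Lemma \ref{lem_solve}, the coefficients of $T_nv_n-f_n$ vanish except at the exceptional pairs. At these they equal $c_i\beta_i$, with $|c_i|\le C\norm{f_{n_i'}}_{F_{n_i'}}\le C$. Now (\ref{resid}) follows from (\ref{Hu}).
\end{proof}

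The function $u$ is of class $C^1$, so it is smooth by (\ref{resid}) and elliptic regularity. On $|t-n|\le1/2$ we have
\begin{equation}\label{ubound}
|u|\le C\Phi,\qquad|\partial_tu|\le C\Phi\max_{|m-n|\le1}k_m .
\end{equation}
If $n$ is regular, then
\begin{equation}\label{shape}
u=\Phi\,(\bc_n+v_n)\quad\text{for }|t-n|<1/4,\qquad\sum_\eta\omega_n(\eta)\norm{(v_n)_\eta}_\infty\le1/k_n .
\end{equation}
By (\ref{kn}), for $|t|\ge1$ the quantity $-\log\Phi(t)$ is comparable to $L^{|t|/P}$, with constants depending on $Q$ and $h$.

The remaining conditions follow from the symmetry and the periodicity of $H$.

\begin{lem}\label{lem_green}
If $h$ is large, all the $c_i$ in (\ref{resid}) vanish.
\end{lem}

\begin{proof}
Since $H$ commutes with translation by $iP$, Green's identity and the decay in (\ref{ubound}) give
\[
\int_{\T^2\times\R}(Hu)(x,t)\,\big\{u(x,t+iP)-u(x,t-iP)\big\}\,dx\,dt=0 .
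\]
Inserting (\ref{resid}), we obtain for every $i\ge1$
\begin{equation}\label{system}
\sum_{l\ge1}c_l\,(a^+_{il}-a^-_{il})=0,\qquad a^\pm_{il}=\int\Phi(t)\beta_l(t)\,u_{\zeta_{n_l}}(t\pm iP)\,dt .
\end{equation}
In the last integral, $t\pm iP$ lies within $1/4$ of the regular index $m=n_l'\pm iP$, so (\ref{shape}) applies.

We have $m=n_l$ only for the term $a^+_{ii}$. For that term $u_{\zeta_{n_i}}\ge\Phi/2$, and (\ref{max}) gives $a^+_{ii}\ge cS_i$. For all other terms, (W3) gives $\min_\pm|\zeta_{n_l}\pm\zeta_m|\ge k_{n_l}/2$. Then (\ref{shape}) gives
\[
|a^\pm_{il}|\le CS_i\,e^{-\rho k_{n_l}/2}.
\]
The indices $n_l$ are distinct, since by (W3) each $n_l$ determines $n_l'$. Dividing (\ref{system}) by $S_i$, we find
\[
\sup_i|c_i|\le C\Big(\sum_ne^{-\rho k_n/2}\Big)\sup_i|c_i| .
\]
The factor on the right is less than $1$ for large $h$.
\end{proof}

From here on $Q$ and $h$ are fixed, and constants may depend on them.

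\begin{proof}[\bf Proof of Theorem \ref{thm_main}]
(a) By Lemmas \ref{lem_fixed} and \ref{lem_green}, $u$ solves (\ref{schr}) with the smooth periodic potential $V=V_0+W$. We pass to the variables $y=(hx_1/2\pi,hx_2/2\pi,t/P)$. Then $H=-\operatorname{div}(A_0\nabla)+V$, where $A_0=A_0(y_3)$ is diagonal and admissible.

The bounds (\ref{decay}) for $u$ follow from (\ref{ubound}), (\ref{shape}) and the estimate for $\Phi$. The cube $z+Y$ contains the slab $|t-n|<1/4$ over a period in $x$, for the regular index $n=z_3P+1$, and $k_n\ge cL^{|z_3|}$. By (\ref{shape}), in this slab $u$ changes sign at least $k_n/h$ times per period along every line parallel to $\zeta_n$. This gives (\ref{nodal}) for $u$.

It remains to remove the potential. Let $-\lambda$ be the lowest eigenvalue of $H$ on $(\R/\Z)^3$, and let $\psi>0$ be its eigenfunction, with $\int_Y\psi^2=1$. It is smooth, and it is even in $y_1$ and $y_2$ because the eigenvalue is simple. The function $\tilde u=u/\psi$ satisfies
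\begin{equation}\label{gs}
-\operatorname{div}(\psi^2A_0\nabla\tilde u)=\lambda\psi^2\tilde u .
\end{equation}
Multiplying by $\tilde u$ and integrating over the cylinder shows that $\lambda>0$.

We eliminate the density in (\ref{gs}) with Knothe's triangular map \cite{Kn}. Put $m_2(y_1,y_2)=\int_0^1\psi^2dy_3$ and $m_1(y_1)=\int_0^1m_2\,dy_2$, and define
\[
\Theta(y)=\Big(\int_0^{y_1}m_1(s)\,ds,\ \ \frac1{m_1}\int_0^{y_2}m_2(y_1,s)\,ds,\ \ \frac1{m_2}\int_0^{y_3}\psi^2(y_1,y_2,s)\,ds\Big).
\]
This is a smooth diffeomorphism of $\R^3$ with $\det\nabla\Theta=\psi^2$. It commutes with integer translations and with the two reflections, and it maps each cube $z+Y$ onto itself. Set
\[
A=\big(\nabla\Theta\,A_0\,(\nabla\Theta)^T\big)\circ\Theta^{-1},\qquad U=\tilde u\circ\Theta^{-1}.
\]
Then $A$ is admissible, and (\ref{gs}) becomes $\cL_1U=\lambda U$. The bounds (\ref{decay}) and (\ref{nodal}), and the symmetries, are preserved.

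(b) We repeat Lemma \ref{lem_fixed} using only the indices $n\ge1$. We take $V_0=0$ and keep only the term $m=2$ in $R_1$. There are now no partners and no exceptional pairs. In particular $\norm{W[w]}_\infty\le C\norm{w}$, with an absolute constant, because $\norm{\beta_{n,\eta}}_\infty\le Ck_n^{1/2}$.

Let $-\mu(w)$ be the lowest eigenvalue of $H_0+W[w]$ on $\T^2\times(\R/P\Z)$. Then $\mu(0)=0$, and the variational principle gives $|\mu(w)-\mu(w')|\le C\norm{w-w'}$. Replace $W$ by $W+\mu(w)$ in $f_n$ and in the products $Wv_n$. The new term $\mu(w)\bc_n$ contains only the frequencies $\pm\zeta_n$, which are not resonant for $n\ge1$. The estimates (\ref{small1}) and (\ref{small2}) are unchanged.

The fixed point gives a solution of $(H_0+W+\mu)u=0$ for $t>1$ that satisfies (\ref{ubound}) and (\ref{shape}). The lowest periodic eigenvalue of this operator is $0$. So (\ref{gs}) holds with $\lambda=0$, and we may take $A=\psi^2A_0$ and $U=u/\psi$.
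\end{proof}

\section{Failure of uniform estimates}

We now deduce Theorems \ref{thm_three}--\ref{thm_heat}. Write $x'=(x_1,x_2,x_3)$. In dimension $d>3$ we use the admissible matrix $\operatorname{diag}(A(y'),I_{d-3})$.

\begin{proof}[\bf Proof of Theorem \ref{thm_three}]
Take $A$ and $U$ from Theorem \ref{thm_main}(b), and let
\[
u_\e(x)=U(x'/\e+me_3),\qquad m=\lceil1/\e\rceil+1 .
\]
Then $\cL_\e u_\e=0$ in $B_1$. The ball $B_R$ contains a full period cell within distance $C\e$ of its lowest point. So (\ref{decay}) gives $\norm{u_\e}_{L^2(B_1)}\le C$ and
\[
\norm{u_\e}_{L^2(B_R)}\ge\e^{d/2}\exp\big(-CL^{(1-R)/\e}\big),\qquad
\norm{u_\e}_{L^2(B_r)}\le C\exp\big(-cL^{(1-r)/\e}\big).
\]
Taking logarithms in (\ref{three}), we obtain $c\,\alpha L^{(1-r)/\e}\le CL^{(1-R)/\e}+\log M$. Hence $\alpha\le C(1+\log M)L^{-(R-r)/\e}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm_nodal}]
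Take $A$, $\lambda$ and $U$ from Theorem \ref{thm_main}(a), and let
\[
u_\e(x)=U(x'/\e-me_3)\,e^{\sqrt\lambda\,x_4/\e},\qquad m=\lfloor R/(2\e)\rfloor .
\]
Then $\cL_\e u_\e=0$ in $\R^d$ and $\norm{u_\e}_{L^2(B_1)}\le Ce^{\sqrt\lambda/\e}$. The cell at height $x_3=m\e$ gives $\norm{u_\e}_{L^2(B_R)}\ge c\e^{d/2}$. In $B_{R/4}$ we have $|x_3/\e-m|\ge R/(4\e)-1$. So (\ref{decay}) and (\ref{nodal}) imply
\[
\norm{u_\e}_{L^2(B_{R/4})}\le Ce^{\sqrt\lambda/\e}\exp\big(-cL^{R/(4\e)}\big),\qquad
\mathcal H^{d-1}\big(\{u_\e=0\}\cap B_{R/4}\big)\ge c\e^{d-1}L^{R/(4\e)}.
\]
The theorem follows with $N=(\sqrt\lambda+1)/\e$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm_heat}]
Choose $\vartheta\in C_0^\infty(0,1)$ equal to $1$ near $a$, such that $\vartheta(x_3)=0$ on $\omega$. Let
\[
z_0(x)=\vartheta(x_3)\,U\big(x/\e-\lfloor a/\e\rfloor e_3\big).
\]
Since $1/\e$ is an integer, $z_0$ and $\cL_\e$ are invariant under reflection across each lateral face of $\Omega$. So $z_0$ satisfies the mixed boundary conditions. By (\ref{decay}) and interior gradient estimates,
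\[
\norm{z_0}_{L^2(\Omega)}\ge c\e^{1/2},\qquad\norm{(\cL_\e-\lambda\e^{-2})z_0}_{L^2(\Omega)}\le\exp\big(-e^{c/\e}\big).
\]
Let $z$ be the solution with initial value $z_0$. The semigroup is contractive in $L^2(\Omega)$, so Duhamel's formula gives
\[
\norm{z(s)-e^{-\lambda s/\e^2}z_0}_{L^2(\Omega)}\le T\exp\big(-e^{c/\e}\big)\qquad\text{for }0\le s\le T .
\]
For small $\e$ it follows that $\norm{z(T)}_{L^2(\Omega)}\ge c\e^{1/2}e^{-\lambda T/\e^2}$. On the other hand, $z_0=0$ on $\omega$, so $\norm{z}_{L^2(\omega\times(0,T))}\le T^{3/2}\exp(-e^{c/\e})$. Decreasing $c$, we obtain the stated inequality.
\end{proof}

\begin{rmk}\label{rmk_el}
{\rm
Let $d\ge4$, and let $A=(a_{ij})$ be a matrix from Theorem \ref{thm_main}. For $\xi\in\R^{d\times d}$ put $s=\xi+\xi^T$, and define an elasticity tensor by the quadratic form
\[
\sum_{i,j\le3}a_{ij}(y')\,s_{i4}s_{j4}+{\sum}'s_{ij}^2,
\]
where the second sum runs over all entries other than $s_{i4}$ and $s_{4i}$, $i\le3$. This tensor is smooth and periodic, and it satisfies the symmetry and ellipticity conditions of \cite{SZ}. On displacements $U(y')e_4$ the corresponding operator acts as $\cL_1$. Hence Theorem \ref{thm_three} holds for systems of elasticity in dimensions $d\ge4$.
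}
\end{rmk}

\end{document}
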